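\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\T}{\mathbb T}
\newcommand{\J}{\mathbb J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ee}{\mathbf e}

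\title[A higher Gan--Gross--Prasad formula]{A higher Gan--Gross--Prasad formula for moduli of unitary shtukas with arbitrary level structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the diagonal cycle on the moduli stack of $\UU(n)\times\UU(n+1)$-shtukas with an even number $r$ of legs, for any level and a possibly ramified double cover. We show that the self-intersection of an isotypic part is the $r$-th central derivative of a Rankin--Selberg $L$-function, provided that the underlying local system is irreducible, the characteristic exceeds $n+1$, and the coefficient prime is suitably chosen. We also determine the class itself. When $r$ is the Selmer rank, it lies on the determinant line of the Selmer group.
\end{abstract}
\maketitle

\section{Introduction}

Yun and Zhang \cite{YZ1,YZ2} proved that the self-intersection of a Heegner--Drinfeld cycle with $r$ legs is the $r$-th central derivative of an $L$-function. Howard--Shnidman \cite{HS} and H.~Li \cite{Li} paired the cycles of two different tori, in the spirit of Gross--Kohnen--Zagier \cite{GKZ}, and Bieker \cite{Bi} allowed deeper levels. These results concern $\mathrm{PGL}_2$. For Rankin--Selberg $L$-functions of higher rank, Liu--Wang \cite{LW} and Wang \cite{Wa} treated split groups with no ramification. This leaves two questions. Does the formula hold for the nonsplit unitary groups of the arithmetic Gan--Gross--Prasad conjecture \cite{GGP,Z1}, at any level? And where do the cycles lie? Gross--Kohnen--Zagier put Heegner points on a single line, and the Birch--Swinnerton-Dyer conjecture suggests that in higher rank this line should be the determinant of the Selmer group.

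This paper answers both questions for an even number of legs, under the hypotheses below. Fix $n\geq1$ and a finite field $k=\mathbb F_q$ of characteristic $p>n+1$. Let $\nu:X'\to X$ be a double cover, possibly ramified, of smooth projective geometrically connected curves over $k$. Write $c$ for its involution, $F'/F$ for the function fields, $\A$ for the adeles of $F$ and $\eta$ for the quadratic character. Take a hermitian space $W_n$ of dimension $n$ over $F'$, put $W_{n+1}=W_n\oplus F'e$ with $(e,e)=1$, and set
\[
H=\UU(W_n)\subset G=\UU(W_n)\times\UU(W_{n+1}),\qquad G'=\mathrm{Res}_{F'/F}(\GL_n\times\GL_{n+1}).
\]
Let $K=K_n\times K_{n+1}\subset G(\A)$ be compact open and $K_H=K\cap H(\A)$. For even $r\geq0$ there is a finite morphism
\[
\Sht^r_H\longrightarrow\Sht^r_G
\]
of smooth Deligne--Mumford stacks of dimensions $rn$ and $2rn$. The image $Z^r$ of the fundamental cycle is the diagonal cycle.

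Let $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ be a cuspidal automorphic representation of $G'(\A)$, with contragredient $\check\Pi$. Let $\cA_\Pi$ be the sum of the cuspidal representations of $G(\A)$ that agree with $\Pi$ at almost all split places, and suppose $\cA_\Pi\neq0$. Fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$. Let $\sigma_m$ be the local system attached to $\Pi_m$ \cite{LL}. \emph{We assume throughout that}
\[
\V=\sigma_n\otimes\sigma_{n+1}(1/2)\quad\text{\emph{is irreducible as a representation of }}\mathrm{Gal}(\overline F/F').
\]
Call $\ell$ \emph{good} if it is odd and some element of $\mathrm{Gal}(\overline F/F'(\mu_{\ell^\infty}))$ fixes no nonzero vector of $\V$. Infinitely many primes are good. If the geometric monodromy group of $\sigma_{n+1}$ contains $\mathrm{SL}_{n+1}$, then $\V$ is automatically irreducible, and $\ell$ is good as soon as it is odd (Lemma \ref{good}).

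Let $M$ be $H^1$ of $X'_{\bar k}$ with coefficients in the middle extension of $\V$. Put $b=\dim M$ and
\[
L(\Pi,s+\tfrac12)=\det(1-q^{-s}\Fr\mid M),\qquad \mathscr L(\Pi,s+\tfrac12)=q^{bs/2}L(\Pi,s+\tfrac12),\qquad \Sel=M^{\Fr}.
\]
Thus $L(\Pi,s)$ is the Rankin--Selberg $L$-function and $\Sel$ is the Selmer group. The $\Pi$-part of the middle compactly supported cohomology of $\Sht^r_G$, modulo the kernel of the cup product, is $\cA_\Pi^K\otimes M^{\otimes r}$ (see Section 3). The cycle $Z^r$ has components $Z^r_\Pi$ and $Z^r_{\check\Pi}$. For $f\in C_c(K\backslash G(\A)/K)$ define the intersection number
\[
\mathbb I_r(f)=\frac{\vol(K_H)^2}{\vol(K)}\,\bigl(f*Z^r_\Pi,\;Z^r_{\check\Pi}\bigr).
\]

On the analytic side, let $\mathscr P_1$ be the Rankin--Selberg period and $\mathscr P_2$ the Flicker period on $\Pi$. For $f'\in C_c^\infty(G'(\A))$ put
\[
\J_\Pi(f',s)=\sum_\Phi\frac{\mathscr P_1(\Pi(f')\Phi,s)\,\overline{\mathscr P_2(\Phi)}}{\langle\Phi,\Phi\rangle},\qquad
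\J^\natural_\Pi(f')=\frac{\J_\Pi(f',s)}{L(\Pi,s+\frac12)}\bigg|_{s=0},
\]
where $\Phi$ runs over an orthogonal basis. The last quotient is entire in $s$. Here is the main result.

\begin{theorem}\label{main}
Suppose that $\ell$ is good or that $L(\Pi,\frac12)\neq0$. If $f$ and $f'$ match in the sense of Jacquet--Rallis, then for every even $r\geq0$,
\[
\mathbb I_r(f)=(\log q)^{-r}\,\mathscr L^{(r)}(\Pi,\tfrac12)\cdot\J^\natural_\Pi(f').
\]
\end{theorem}

Without ramification the last factor is explicit. Put $L(\Pi,\mathrm{Ad},s)=\prod_{m=n,n+1}L(\Pi_m,\mathrm{As}^{(-1)^m},s)$. This product of Asai $L$-functions is the adjoint $L$-function for $G$.

\begin{theorem}\label{unram}
Suppose that $\nu$ is \'etale, that $\Pi$ is everywhere unramified, and that $K$ is defined by an everywhere self-dual lattice in $W_n$. Let $g_X$ be the genus of $X$. Under the hypothesis of Theorem \ref{main}, for every even $r\geq0$,
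\[
\bigl(Z^r_\Pi,Z^r_{\check\Pi}\bigr)=\frac{q^{-(n+1)^2(g_X-1)}}{4(\log q)^r}\cdot\frac{\mathscr L^{(r)}(\Pi,\frac12)}{L(\Pi,\mathrm{Ad},1)}.
\]
\end{theorem}

The third result locates the cycles. It does not assume that Frobenius is semisimple on $M$.

\begin{theorem}\label{line}
If the root number of $L(\Pi,s)$ is $-1$, then $Z^r_\Pi=0$ for all even $r$. If it is $+1$, then $\rho=\dim\Sel$ is even and
\[
Z^r_\Pi=\varphi\otimes\tau_r .
\]
Here $\varphi\in\cA^K_\Pi$ is independent of $r$, and $\tau_r\in M^{\otimes r}$ is an explicit tensor independent of $K$ and of $W_n$. One has $\tau_r=0$ for $r<\rho$, and $\tau_\rho$ spans $\bigwedge^\rho\Sel$. Moreover $\varphi\neq0$ whenever Theorem \ref{main} applies with $\J^\natural_\Pi(f')\neq0$. In the situation of Theorem \ref{unram}, the root number is $+1$ and $\varphi\neq0$.
\end{theorem}

The proof needs no model of $\Sht^r_G$ over the bad places. Section 2 describes the $\Pi$-part of the cohomology. Section 3 shows that the cycles $Z^r$, taken together, form a twisted trace on the Clifford algebra of $M$. In Section 4 this gives Theorem \ref{main} up to a constant independent of $r$. Section 5 finds the constant when $L(\Pi,\frac12)\neq0$, using the relative trace formula of \cite{JR} and Yun's fundamental lemma \cite{Y}. The main difficulty is the case $L(\Pi,\frac12)=0$, where the formula with no legs reads $0=0$. Section 6 treats it by congruences with twists of $\Pi$ by characters of large $\ell$-power order.

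The Clifford algebra and its link with higher derivatives come from Liu--Wang \cite{LW}, who follow \cite{BZSV} and work with Hecke eigensheaves. Here the relations are proved directly on shtukas. The limit over auxiliary places is modelled on Taylor--Wiles patching \cite{TW}, and the pairing in Section 6.2 is of Mazur--Tate type \cite{MT}.

Some things are not proved here. Odd $r$, and with it the height formula for $r=1$, is out of reach, because the method lowers the number of legs two at a time. Irreducibility of $\V$ is needed in Section 6, since a conjugate self-dual summand of sign $-1$ would make all our twists vanish at the center. Finally, at the nonsplit bad places the matching pair is part of the data. We do not prove that every function has a match there.

\section{Setting up the shtuka side}

Put $N=n(n+1)$ and $d=2n-1$. Let $S$ be a finite set of places of $F$ outside which $\nu$ and $\Pi$ are unramified and $K$ is defined by a self-dual lattice in $W_n$. Put $U'=X'-\nu^{-1}S$. We enlarge $S$ whenever convenient. A bar over a space denotes base change to $\bar k$.

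\subsection{The local system and the good primes}
The central character of $\Pi_m$ is a base change from $\UU(1)$. It is therefore trivial on $\A^\times$ and of finite order. By \cite{LL}, $\V$ is pure of weight $-1$ and $\Pi$ is tempered outside $S$. The local system of $\check\Pi$ is $\check\V=\V^\vee(1)$, and $\check\V\simeq c^*\V$ by Chebotarev's theorem.

Since $\V$ is irreducible of rank $N>1$, it has no geometric invariants or coinvariants. The space $M_c=H^1_c(\overline{U'},\V)$ maps onto $M$, and the kernel has negative weights. Hence $\Sel=M_c^{\Fr}=H^1(U',\V)$. Also $\det(1-q^{-s}\Fr\mid M_c)$ is the partial $L$-function $L^S(\Pi,s+\frac12)$.

\begin{lemma}\label{good}
Infinitely many primes are good. If the geometric monodromy group of $\sigma_{n+1}$ contains $\mathrm{SL}_{n+1}$, then $\V$ is irreducible, and $\ell$ is good if it is odd.
\end{lemma}
\begin{proof}
The arithmetic and geometric monodromy groups of $\sigma_n\oplus\sigma_{n+1}$ have the same identity component, and it is semisimple \cite[\S1.3]{De}. The number $d_0$ of components of the arithmetic group is independent of $\ell$, by a theorem of Serre \cite[Proposition 6.14]{LP}. Take $a\geq1$ with $2^a\geq d_0$ and an odd prime $\ell$ dividing $q^{2^a}+1$. Infinitely many primes arise in this way.

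Let $\delta\in\widehat{\mathbb Z}$ have $2$-component $2^{a+1}$ and all other components zero. Galois elements of degree $\delta$ fix $\mu_{\ell^\infty}$ and act on the half Tate twist by $-1$. As $d_0$ divides $\delta$, their images are Zariski dense in the geometric monodromy group. One of them has no eigenvalue $-1$ on $\sigma_n\otimes\sigma_{n+1}$, so $\ell$ is good.

For the second claim, $\mathfrak{sl}_{n+1}$ has no nontrivial representation of dimension $n$. So the geometric monodromy group contains $1\times\mathrm{SL}_{n+1}$, which gives both assertions.
\end{proof}

\subsection{The moduli of unitary shtukas}
We use the stacks of \cite[\S12.3]{VL}. A point of $\Sht^r_{\UU(W_m)}$ consists of legs $x_1,\dots,x_r\in U'$ and a chain
\[
\mathcal F_0\dashrightarrow\mathcal F_1\dashrightarrow\cdots\dashrightarrow\mathcal F_r\simeq{}^\tau\mathcal F_0
\]
of torsors under a smooth model of $\UU(W_m)$, with level structure at $S$. Away from $S$ these are hermitian bundles of rank $m$. The $i$-th arrow is an isomorphism away from $\nu(x_i)$ and has relative position $(1,0,\dots,0)$ at $x_i$. This stack is separated and smooth over $U'^r$, of relative dimension $r(m-1)$. The stack $\pi:\Sht^r_G\to U'^r$ is the fiber product of these for $m=n$ and $m=n+1$. By the Hasse principle, $\Sht^0_G=[G]/K$, where $[G]=G(F)\backslash G(\A)$.

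The stack $\Sht^r_H$, of level $K_H$, is finite \'etale over the first factor of $\Sht^r_G$. So it is finite and unramified over $\Sht^r_G$.

The partial Frobenius $\Fr_1$ drops $\mathcal F_0$ and appends ${}^\tau\mathcal F_1$. It covers $(x_1,\dots,x_r)\mapsto(x_2,\dots,x_r,\Fr\,x_1)$. On the local model it is the Frobenius of the first factor, so on $\Sht^r_{\UU(W_m)}$ it has degree $q^m$.

\subsection{Review of the cohomology sheaves}
Let $\widehat G=\GL_n\times\GL_{n+1}$ and let $\mathcal W$ be the Weil group of $U'$. We use the following facts.
\begin{enumerate}
\item For a finite set $I$ and a representation $W$ of $\widehat G^I$, the compactly supported cohomology of shtukas is an ind-constructible complex $\cH_{I,W}$ on $U'^I$. It is functorial in $W$, is compatible with fusion of legs, and carries partial Frobenii \cite[\S12.3]{VL}. (That paper uses representations of the $L$-group. Our complexes are summands of the pullbacks of those attached to induced representations.)
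\item The cohomology sheaves of $\cH_{I,W}$ are ind-lisse, and their stalks are representations of $\mathcal W^I$ \cite[\S6]{X}.
\item For a representation $W'$ of $\widehat G$ and $\gamma\in\mathcal W$, let $S_{W'}(\gamma)$ be the operator that creates two legs $W'\boxtimes W'^\vee$, applies $(\gamma,1)$, and annihilates them. These operators commute with the structures above. For $\gamma$ the Frobenius at a split place, they are the spherical Hecke operators \cite[Proposition 6.2, \S12.3]{VL}.
\end{enumerate}

Let $V=\mathrm{std}_n\otimes\mathrm{std}_{n+1}$. Giving each leg an additional half Tate twist, we get
\[
\cH_r:=\cH_{\{1,\dots,r\},V^{\boxtimes r}}(r/2)=R\pi_!\Ql(rn)[rd].
\]
On $\cH_r$, the operator $q^{-n}\Fr_1^*$ is the partial Frobenius composed with the cyclic permutation. A leg $(x,V^\vee)$ is the same as a leg $(cx,V)$.

The action of $\mathcal W$ through any one leg satisfies the polarized Cayley--Hamilton identity of degree $N$, with $S_V$ as the trace, up to the half twist. To see this, create $N$ pairs of legs, apply $\gamma_1,\dots,\gamma_N$, antisymmetrize the $N+1$ copies of $V$, and annihilate the pairs. The result is zero because $\bigwedge^{N+1}V=0$. This is the argument of \cite[Proposition 7.1]{VL}.

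\subsection{Two colliding legs}
Forgetting the $i$-th term of the chain gives a small proper birational map $\Sht^r_G\to\Sht^{r,i}_G$. The exchange of $x_i$ and $x_{i+1}$ acts on the target and on its intersection complex. This defines an operator $s_i$ on $\cH_r$. It agrees with the permutation action in (1). No sign appears, since
\[
P=\mathbb P^{n-1}\times\mathbb P^n
\]
has only even cohomology.

Consider the locus where $x_{i+1}=cx_i$ and the two modifications cancel. It is a $P$-bundle over $\Sht^{r-2}_G\times U'$. Pulling and pushing along it gives mutually adjoint maps
\[
\cH_{r-2}\boxtimes\Ql(1)\xrightarrow{\ \mathcal C_i\ }\cH_r|_{x_{i+1}=cx_i}\xrightarrow{\ \mathcal D_i\ }\cH_{r-2}\boxtimes\Ql(1).
\]
Up to nonzero constants these are the creation and annihilation operators. Let $\mathcal P_i$ be the pullback of the $P$-bundle to $\Sht^{r-2}_H\times U'$.

\begin{lemma}\label{flop}
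One has $\mathcal D_i\mathcal C_i=-N$ and $s_i\mathcal C_i=-\mathcal C_i$. In the Borel--Moore homology of $\Sht^r_G$,
\[
s_i[Z^r]=[Z^r]+(-1)^{n-1}[\mathcal P_i].
\]
\end{lemma}
\begin{proof}
\'Etale locally, the map $\Sht^{r,i}_H\to\Sht^{r,i}_G$ and the resolutions are isomorphic to their analogues for Beilinson--Drinfeld Schubert varieties. This is \cite[Proposition 2.11]{VL}, applied with a trivialization for $G$ that extends one for $H$.

Over $\Sht^{r,i}_H$, the resolution $\Sht^r_G\to\Sht_G^{r,i}$ has positive-dimensional fibers along two loci. On the first, $x_{i+1}=x_i$ and the relative position is $(1,1,0,\dots,0)$. It has codimension $3$ and fibers $\mathbb P^1\times\mathbb P^1$. On the second the modifications cancel. It has codimension $d$ and fibers $P$, of dimension $d$. So the preimage of $\Sht^{r,i}_H$ has dimension $rn$, and its top-dimensional components are those of $\Sht^r_H$ and $\mathcal P_i$. The last formula therefore holds with some coefficient $\kappa$, which we compute locally.

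Up to a smooth factor, the local model along the second locus is
\[
\{(A_n,A_{n+1}):A_m\in\mathrm{Mat}_m,\ \operatorname{rk}A_m\leq1,\ \tr A_n=\tr A_{n+1}\}.
\]
The common trace measures the distance from $x_{i+1}$ to $cx_i$. The model for $H$ is given by $A_{n+1}=A_n\oplus0$. The resolution $Y^+$ chooses lines containing the images, and $Y^-$ chooses hyperplanes contained in the kernels. Each $Y^\pm$ is a vector bundle over $P^\pm\simeq P$. It is an extension of $\cO$ by $\Omega_P$, the subbundle where the trace vanishes. Hence $\mathcal D_i\mathcal C_i=\int_Pc_d(\Omega_P)=-N$.

For one factor $\mathrm{Mat}_m$ we have a standard flop. By the excess intersection formula on the common blow-up, it sends the class of the exceptional $\mathbb P^{m-1}$ to $(-1)^{m-1}$ times that of the dual space. The identification of intersection complexes for $G$ is the tensor product of the two. It therefore sends $[P^+]$ to $-[P^-]$, which means $s_i\mathcal C_i=-\mathcal C_i$.

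Let $\mathbb G_m$ scale the matrices, with equivariant parameter $\hbar$. The cycle $Z^\pm\subset Y^\pm$ for $H$ is a subbundle over the diagonal $\mathbb P^{n-1}\subset P$, with quotient $\Omega_{\mathbb P^n}$. The equivariant intersection numbers are
\[
Z^\pm\cdot P^\pm=\hbar\int_{\mathbb P^{n-1}}c_{n-1}(\Omega_{\mathbb P^n})=(-1)^{n-1}\tfrac N2\hbar,\qquad P^\pm\cdot P^\pm=-N\hbar.
\]
The identification of intersection complexes preserves these pairings. So $(Z^-+\kappa P^-)\cdot(-P^-)=Z^+\cdot P^+$, and $\kappa=(-1)^{n-1}$.
\end{proof}

\subsection{The $\Pi$-part of the cohomology}
Let $\cH_r^\Pi\subset\cH^0_r$ be the subsheaf on which every $S_{W'}(\gamma)$ acts by the trace of $(\sigma_n(\gamma),\sigma_{n+1}(\gamma))$ on $W'$. Then $\cH^\Pi_0=\cA^K_\Pi$. One inclusion follows from continuity and Chebotarev's theorem, and the other from Lemma \ref{proj} below. Fix nonzero maps
\[
\ee:\Ql(1)\to\V\otimes c^*\V,\qquad\check\ee:\Ql(1)\to\check\V\otimes c^*\check\V,\qquad\langle\ee,\check\ee\rangle=-N.
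\]
The next statement is a case of the decomposition of Lafforgue--Zhu \cite{LZ}. Their result is conditional for nonsplit groups, so we prove what we need.

\begin{proposition}\label{structure}
For even $r$ there are unique $\mathcal W^r$-equivariant isomorphisms $\iota_r:\cA^K_\Pi\otimes\V^{\boxtimes r}\to\cH^\Pi_r$ such that $\iota_0=\mathrm{id}$ and $\mathcal C_i$ becomes insertion of $\ee$. Under them:
\begin{enumerate}
\item $s_i$ exchanges two factors, and $\mathcal D_i$ is contraction with $\check\ee$;
\item the cup product with $\cH_r^{\check\Pi}$ is the natural pairing of $\V^{\boxtimes r}$ with $\check\V^{\boxtimes r}$, times the pairing $\langle\ ,\ \rangle_K$ given by summing over the groupoid $[G]/K$.
\end{enumerate}
Moreover $\ee$ and $\check\ee$ change sign when one applies $c$ and exchanges the factors.
\end{proposition}
\begin{proof}
The Cayley--Hamilton quotient of $\Ql[\mathcal W]$ for the trace of an irreducible representation is the endomorphism algebra of that representation \cite[Theorem 2.22]{Ch}. Hence $\cH^\Pi_r=\mathcal N_r\otimes\V^{\boxtimes r}$ for a vector space $\mathcal N_r$. By Schur's lemma, $\mathcal C_i=\mathsf c_i\otimes\ee$ and $\mathcal D_i=\mathsf d_i\otimes\check\ee$ for linear maps $\mathsf c_i,\mathsf d_i$ between the $\mathcal N$'s. Lemma \ref{flop} gives $\mathsf d_i\mathsf c_i=1$.

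The symmetric group acts on $\cH_r^\Pi$ by permuting the factors $\V$ and by some action on $\mathcal N_r$. We claim the latter is trivial. As $\mathsf c_i$ is injective, we may assume $r>N$. Since $\bigwedge^{N+1}V=0$, the sign character of a subgroup $\mathfrak S_{N+1}$ does not occur in $\mathcal N_r\otimes\V^{\otimes(N+1)}$. But every irreducible representation other than the sign occurs in $\V^{\otimes(N+1)}$. This proves the claim.

It follows that $\mathsf c_i=\mathsf c$ and $\mathsf d_i=\mathsf d$ do not depend on $i$. Creating one pair of legs commutes with annihilating a disjoint pair, so $\mathsf c\mathsf d=\mathsf d\mathsf c=1$ on $\mathcal N_r$ for $r\geq2$. Thus $\mathsf c^{r/2}$ identifies $\cA_\Pi^K$ with $\mathcal N_r$. This gives $\iota_r$ and (1). Uniqueness holds because $\ee^{\otimes r/2}$ generates $\V^{\boxtimes r}$.

The cup product is $\mathcal W^r$-equivariant, so it suffices to check (2) on $\ee^{\otimes r/2}$ and $\check\ee^{\otimes r/2}$. There both sides are $(-N)^{r/2}\langle\ ,\ \rangle_K$. The last assertion follows from $s_1\mathcal C_1=-\mathcal C_1$.
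\end{proof}

By uniqueness, the $\iota_r$ are compatible with change of level and with the action of $G(\A)$. We must still lift them from $\cH^0_r$ to the complex $\cH_r$. Let $u$ be a split place where $K$ and $\Pi$ are unramified. Let $\mathscr H_u$ be its spherical Hecke algebra and $\mathfrak m_u$ the maximal ideal of $\Pi$. Put $u$ in $S$, so that $\mathscr H_u$ acts by finite \'etale correspondences.

\begin{lemma}\label{lift}
For $\phi\in\cA_\Pi^K$, the map $\iota_r(\phi\otimes-)$ lifts uniquely to a morphism $\tilde\iota_r(\phi):\V^{\boxtimes r}\to\cH_r$ over $\bar k$ that is killed by $\mathfrak m_u$. These lifts are compatible with $s_i$, $\mathcal D_i$, the partial Frobenii and $G(\A)$.
\end{lemma}
\begin{proof}
We first show that the localization of $\cH^a_r$ at $\mathfrak m_u$ vanishes for $a<0$. This sheaf extends to an ind-lisse sheaf across $u$, so take a vector in the stalk at $(w,\dots,w)$, where $w$ lies above $u$. Consider the module that it generates under $\mathscr H_u$ and the $r$ commuting Frobenius elements at $w$. By Cayley--Hamilton this module is finite over $\mathscr H_u$, and modulo $\mathfrak m_u$ the eigenvalues of total Frobenius have weight $-r$. By Deligne's theorem they have weight at most $a-r$. So the module is zero modulo $\mathfrak m_u$, and Nakayama's lemma applies.

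For any lisse sheaf $\mathcal G$, the map $\Hom(\mathcal G,\cH_r)\to\Hom(\mathcal G,\cH^0_r)$ is therefore bijective after localizing at $\mathfrak m_u$, hence bijective on $\mathfrak m_u$-torsion. The same holds after any base change. This gives the lifts, and their uniqueness gives the compatibilities and independence of $u$.
\end{proof}

\section{The Clifford relations for the diagonal cycles}

\subsection{The cycles as functionals}
Apply $H^r_c(\overline{U'}^{\,r},-)$ to $\tilde\iota_r(\phi)$. For $a=a_1\cdots a_r\in M_c^{\otimes r}$ we obtain a class
\[
[\phi;a]\in H^{2rn}_c(\overline{\Sht^r_G},\Ql(rn)).
\]
The span of these classes is what we call the $\Pi$-part. By Proposition \ref{structure} and the K\"unneth sign rule,
\begin{equation}\label{cup}
\bigl([\phi;a],[\check\phi;\check a]\bigr)=(-1)^{r/2}\langle\phi,\check\phi\rangle_K\prod_i\langle a_i,\check a_i\rangle .
\end{equation}
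Modulo the kernel of this pairing, the $\Pi$-part is $\cA_\Pi^K\otimes M^{\otimes r}$. Define
\[
z_\phi(a)=\vol(K_H)\int_{\Sht^r_H}[\phi;a].
\]
This is independent of $K$ and compatible with enlarging $S$. The map $\phi\mapsto z_\phi$ is $H(\A)$-invariant, and for $r=0$ it is the period $z_\phi(1)=\int_{[H]}\phi$. Finally put
\[
B(x,y)=(-1)^n\int_{\overline{U'}}\langle x\cup c^*y,\check\ee\rangle\qquad(x,y\in M_c).
\]
Since $\check\ee$ is skew, $B$ is symmetric. It is $\Fr$-invariant, and by Poincar\'e duality it descends to a nondegenerate form on $M$.

\subsection{The two relations}
\begin{definition}
Let $E$ be a vector space with a symmetric form $B$ and an isometry $\Fr$. A \emph{twisted trace} is a linear form $z$ on $\bigoplus_{r\text{ even}}E^{\otimes r}$ such that, for $x,y\in E$ and tensors $a,a'$,
\begin{align}
z(a\,xy\,a')+z(a\,yx\,a')&=B(x,y)\,z(aa'),\label{rel1}\\
z(a\,x)&=-z(\Fr(x)\,a).\label{rel2}
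\end{align}
\end{definition}

Moving $x$ from the last position to the first gives
\begin{equation}\label{rec}
z\bigl((1-\Fr)x\cdot a_1\cdots a_{r-1}\bigr)=\sum_j(-1)^{j-1}B(x,a_j)\,z(a_1\cdots\widehat{a_j}\cdots a_{r-1}).
\end{equation}

\begin{proposition}\label{cliff}
The functional $z_\phi$ is a twisted trace on $M_c$, and it descends to $M$.
\end{proposition}
\begin{proof}
The classes $a_i$ have odd degree, so $s_i$ acts on $M_c^{\otimes r}$ as minus the transposition. The integral over $\mathcal P_i$ is computed by applying $\mathcal D_i$ and then integrating over $\Sht^{r-2}_H\times U'$. Thus \eqref{rel1} is Lemma \ref{flop}.

The operator $q^{-n}\Fr_1^*$ sends $[\phi;a\,x]$ to $(-1)^{r-1}[\phi;\Fr(x)\,a]$. It preserves the integral over $\Sht^r_H$, on which $\Fr_1$ has degree $q^n$. This is \eqref{rel2}.

The kernel of $M_c\to M$ is the radical of $B$, and $1-\Fr$ is invertible on it. By \eqref{rec}, $z_\phi$ vanishes when the first entry lies in this kernel. By \eqref{rel1} the same holds for every entry.
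\end{proof}

Write $\check M,\check B,\check z$ for the corresponding objects for $\check\Pi$. By the proposition and \eqref{cup}, there is a unique $Z^r_\Pi\in\cA_\Pi^K\otimes M^{\otimes r}$ whose cup product with the $\check\Pi$-part is integration over $\Sht^r_H$. We define $Z^r_{\check\Pi}$ in the same way. These are the classes of the introduction.

Define $J:M_c\to\check M_c$ by applying $c^*$ and contracting with $(-1)^n\check\ee$, so that $\langle x,Jy\rangle=B(x,y)$. If $v_i$ and $v'_i$ are bases of $\V$ and $c^*\V$ that are dual under $\check\ee$, our normalization says that $\ee=-\sum v_i\otimes v'_i$. Together with skewness this gives $\check B(Jx,Jy)=-B(x,y)$. Hence
\[
z'_{\check\phi}(a_1\cdots a_r):=(-1)^{r/2}\,\check z_{\check\phi}(Ja_1\cdots Ja_r)
\]
is a twisted trace for the same form $B$.

Let $x_1,\dots,x_b$ be an orthonormal basis of $M$, and write $x_{\mathbf i}=x_{i_1}\cdots x_{i_r}$. Let $\phi$ and $\check\phi$ run over bases of $\cA^K_\Pi$ and $\cA^K_{\check\Pi}$ that are dual under $\int_{[G]}$. Then \eqref{cup} gives
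\begin{equation}\label{Ir}
\mathbb I_r(f)=\sum_\phi\ \sum_{\mathbf i\in\{1,\dots,b\}^r}z_{f\phi}(x_{\mathbf i})\,z'_{\check\phi}(x_{\mathbf i}).
\end{equation}

\subsection{Twisting by a character}\label{twist}
Let $\chi$ be a character of $[\UU(1)]$. View it on $G(\A)$ through the determinant of the first factor, and on $G'(\A)$ by base change. Put $\Pi_\chi=\Pi\otimes\chi$. Then $\cA_{\Pi_\chi}=\chi\cA_\Pi$, and the local system of $\Pi_\chi$ is $\V\otimes\cL_\chi$ with $\cL_\chi$ of rank one.

By Lang's form of class field theory, the $\chi$-part of the finite \'etale cover $\Sht^r_{\UU(1)}\to U'^r$ is $\cL_\chi^{\boxtimes r}$. So $\cL_\chi^{\boxtimes r}$ becomes trivial on $\Sht^r_{\UU(1)}$. We normalize the trivialization to be the function $\chi$ over the locus $x_{2i}=cx_{2i-1}$, using $\cL_\chi\otimes c^*\cL_\chi\simeq\Ql$. This construction works equally for characters with values in a group ring.

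Then $\tilde\iota_r(\chi\phi)$ is the product of $\tilde\iota_r(\phi)$ with the pullback of this trivialization. Indeed, the product has the properties that characterize it in Proposition \ref{structure} and Lemma \ref{lift}.

\section{Computing the intersection number up to a constant}

\subsection{Twisted traces}
Let $(E,B,\Fr)$ be as above and $a=(a_1,\dots,a_r)\in E^r$ with $r$ even. Put $\lambda_{ij}=0,\frac12,1$ according as $i<j$, $i=j$, $i>j$. The power series
\begin{equation}\label{pdef}
\det(1-T\Fr\mid E)\cdot\det\Bigl(B\bigl((1-T\Fr)^{-1}a_i,a_j\bigr)-\lambda_{ij}B(a_i,a_j)\Bigr)_{i,j}
\end{equation}
is the determinant of a bordered matrix, so it is a polynomial in $T$. Let $\mathsf p_E(a)$ be its value at $T=1$.

\begin{proposition}\label{spin}
If $\det(-\Fr\mid M)=-1$, every twisted trace on $M$ is zero. Otherwise they form a line, which has a generator $\tau$ with the following properties.
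\begin{enumerate}
\item $\sum_{\mathbf i}\tau(x_{\mathbf i})^2=(\log q)^{-r}\mathscr L^{(r)}(\Pi,\frac12)$ for every even $r$.
\item $\tau(a_1\cdots a_r)^2=\mathsf p_M(a)$.
\item The least $r$ with $\tau|_{M^{\otimes r}}\neq0$ is $\rho=\dim M^{\Fr}$, and $\tau|_{M^{\otimes\rho}}$ is a volume form on $M/(1-\Fr)M$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathrm{Cl}$ be the Clifford algebra with relations $xy+yx=B(x,y)$. Let $[\,\cdot\,]_0$ be its trace, normalized by $[1]_0=1$. By \eqref{rel1}, a twisted trace is $a\mapsto[\Theta a]_0$ for a unique even $\Theta\in\mathrm{Cl}$. Relation \eqref{rel2} says that $x\Theta=-\Theta\Fr(x)$ for $x\in M$. As $\mathrm{Cl}$ is graded simple, a nonzero solution is invertible. So one exists exactly when $-\Fr\in\mathrm{SO}(M)$, and it is unique up to a scalar. In that case take $\Theta\in\mathrm{Spin}(M)$ and put
\[
\tau(a)=2^{b/2}[\Theta a]_0 .
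\]

For (1) we show that
\[
\sum_r\frac{y^r}{r!}\sum_{\mathbf i}\tau(x_{\mathbf i})^2=e^{by/2}\det(1-e^{-y}\Fr).
\]
The coefficients on both sides are regular class functions of $\Theta$, so we may take $\Theta$ in a maximal torus. Both sides are multiplicative in orthogonal sums, which reduces us to a line or a plane. For a line, $\Fr=-1$ and both sides are $2\cosh(y/2)$. For a plane, $\Theta=\alpha+2\beta x_1x_2$ with $\alpha^2+\beta^2=1$, and $\tr\Fr=2(\beta^2-\alpha^2)$. Words in which both letters occur an even number of times contribute $4\alpha^2\cosh^2(y/2)$. The other words contribute $4\beta^2\sinh^2(y/2)$. The sum is $e^y+e^{-y}-\tr\Fr$, as required.

For (2) we may assume by density that $1-\Fr$ is invertible. The matrix in \eqref{pdef} is then skew at $T=1$. By \eqref{rec}, $\tau(a)$ is $\tau(1)$ times its Pfaffian, and $\tau(1)^2=\det(1-\Fr)$ by (1).

For (3), let $r$ be minimal and $\omega=\tau|_{M^{\otimes r}}$. By \eqref{rel1} and \eqref{rec}, $\omega$ is an alternating form on $M/(1-\Fr)M$. The dual of this space consists of the forms $B(x,\cdot)$ with $x\in M^{\Fr}$. For such $x$, relation \eqref{rec} in degree $r+2$ says that $B(x,\cdot)\wedge\omega=0$. Hence $\omega$ has top degree.
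\end{proof}

\subsection{The remaining constant}
The root number of $L(\Pi,s)$ is $\det(-\Fr\mid M)$. If it is $-1$, then $\mathbb I_r(f)$ and the even derivatives of $\mathscr L$ all vanish, and Theorem \ref{main} holds. From now on, when speaking of $\tau$, we assume that it is $+1$. Write $z_\phi=\alpha(\phi)\tau$ and $z'_{\check\phi}=\alpha'(\check\phi)\tau$, and put $\mathfrak c_\Pi(f)=\sum_\phi\alpha(f\phi)\alpha'(\check\phi)$. By \eqref{Ir},
\begin{equation}\label{upto}
\mathbb I_r(f)=(\log q)^{-r}\mathscr L^{(r)}(\Pi,\tfrac12)\cdot\mathfrak c_\Pi(f)\qquad\text{for all even }r.
\end{equation}
It remains to prove that
\begin{equation}\label{goal}
\mathfrak c_\Pi(f)=\J^\natural_\Pi(f')\qquad\text{for all matching pairs }(f,f').
\end{equation}

We rewrite this in a form suited to congruences. Let $\J^S_\Pi(f')$ be the value at $s=0$ of $\J_\Pi(f',s)/L^S(\Pi,s+\frac12)$. For $a\in M_c^r$ put
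\begin{equation}\label{Ddef}
D_\Pi(f,f';a)=\sum_\phi z_{f\phi}(a)\,z'_{\check\phi}(a)-\J^S_\Pi(f')\,\mathsf p_{M_c}(a).
\end{equation}
Now $\mathsf p_{M_c}(a)$ is $\mathsf p_M(a)$ times the central value of $L^S/L$. So Proposition \ref{spin}(2) gives
\begin{equation}\label{Dval}
D_\Pi(f,f';a)=\bigl(\mathfrak c_\Pi(f)-\J^\natural_\Pi(f')\bigr)\,\tau(a)^2 .
\end{equation}

\section{The analytic side}

\subsection{The periods and the orbital integrals}
Let $H_1=\mathrm{Res}_{F'/F}\GL_n$, embedded diagonally in $G'$. Let $H_2=\GL_n\times\GL_{n+1}$ over $F$, with center $Z$ and character $\eta_2=\eta(\det h_n)^{n-1}\eta(\det h_{n+1})^n$. The periods are
\[
\mathscr P_1(\Phi,s)=\int_{[H_1]}\Phi(h)|\det h|^sdh,\qquad\mathscr P_2(\Phi)=\int_{Z(\A)\backslash[H_2]}\Phi(h)\eta_2(h)\,dh .
\]
The Petersson product is taken over $Z(\A)\backslash[G']$. Outside $S$, all Haar measures give volume $1$ to the maximal compact subgroups. By \cite{JPSS}, $\mathscr P_1(\Phi,s)$ is a product of local zeta integrals and an entire multiple of $L(\Pi,s+\frac12)$.

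We recall the comparison of orbits from \cite{JR} and \cite[\S2]{Z1}. For $\gamma=(\gamma_n,\gamma_{n+1})\in G'$ put $g=\gamma_n^{-1}\gamma_{n+1}$ and $\mathsf s=g\bar g^{-1}$. One says that $\gamma$ matches $\delta\in G$ if $\mathsf s$ is conjugate to $\delta_n^{-1}\delta_{n+1}$ under $\GL_n(F')$. The regular semisimple $H_1\times H_2$-orbits correspond bijectively to the regular semisimple $H\times H$-orbits, taken over all hermitian spaces $W_n$. These orbits are closed and have trivial stabilizers. The same holds locally. Put
\begin{gather*}
\Orb(\delta,f_v)=\iint f_v(h_1^{-1}\delta h_2)\,dh_1dh_2,\qquad\Orb(\gamma,f'_v)=\iint f'_v(h_1^{-1}\gamma h_2)\eta_2(h_2)\,dh_1dh_2,\\
x(\gamma)=(\det\bar g)^n\det(e,\mathsf se,\dots,\mathsf s^ne).
\end{gather*}
Let $v\notin S$ be inert. Since $p>n+1$, Yun's fundamental lemma \cite{Y} applies. It says that $(-1)^{v(x(\gamma))}\Orb(\gamma,1_{K'_v})$ equals $\Orb(\delta,1_{K_v})$ if $\gamma$ matches $\delta\in G(F_v)$, and is zero if there is no such $\delta$. At a split place, $G'(F_v)=G(F_v)^2$, and $f_1\otimes f_2$ has the same orbital integrals as $f_1*f_2^\vee$, where $f_2^\vee(g)=f_2(g^{-1})$.

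\begin{definition}
Let $f=f_S\otimes1_{K^S}$ and $f'=f'_S\otimes1_{K'^S}$. They \emph{match} if for every regular semisimple $\gamma\in G'(F)$ the number
\[
\Orb(\gamma,f'_S)\prod_{v\notin S\text{ inert}}(-1)^{v(x(\gamma))}
\]
equals $\Orb(\delta,f_S)$ when $\gamma$ matches $\delta\in G(F_S)$, and is zero when there is no such $\delta$.
\end{definition}

Local smooth transfers at the places of $S$ give matching pairs. Matching is preserved by enlarging $S$ and by inserting $f_1*f_2^\vee$ and $f_1\otimes f_2$ at further split places. By the Hasse principle, matching functions have the same global orbital integrals.

\subsection{Choosing the test functions}
Let $v\notin S$ be split, with places $w,\bar w$ above it. Identify $G(F_v)$ with $\GL_n(F_v)\times\GL_{n+1}(F_v)$ through $w$. Then $\pi_v=\Pi_w$ is an irreducible unitary principal series and $\Pi_{\bar w}=\check\pi_v$. By the local-global compatibility of \cite{GL}, every constituent of $\cA_\Pi$ has component $\pi_v$ at $v$.

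The $H(F_v)$-invariant functionals $\lambda$ on $\pi_v$ and $\check\lambda$ on $\check\pi_v$ are unique up to scalars \cite{AAG}. They are given by the Rankin--Selberg integrals, so they are nonzero on the spherical vectors. As functions of $f_v=f_1*f_2^\vee$, both $\mathbb I_0(f)$ and $\J_\Pi(f',0)$ are therefore multiples of
\[
\J_v(f_v)=\lambda(\pi_v(f_v)\check\lambda),\qquad\text{where }\J_v(1_{K_v})\neq0.
\]
Lemmas like the next one were proved in characteristic zero by Ichino--Zhang (appendix to \cite{Z2}) and Disegni--Zhang \cite{DZ}.

\begin{lemma}\label{reg}
There is an $f_v$ with regular semisimple support and $\J_v(f_v)\neq0$.
\end{lemma}
\begin{proof}
Let $\mathsf B^\pm$ be opposite Borel subgroups of $G(F_v)$, with unipotent radicals $R^\pm$. Let $\Omega_1$ be the open $(H,\mathsf B^-)$ double coset and $\Omega_2$ the open $(\mathsf B^+,H)$ double coset. The regular semisimple set is the nonvanishing locus of a bi-$H$-invariant regular function $\Delta$.

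Take a generic dominant cocharacter $\mu$ and a uniformizer $\varpi$. The lowest coefficient of the Laurent polynomial $y\mapsto\Delta(g_1\mu(y)g_2)$ is an eigenfunction of $H\times\mathsf B^-$ in $g_1$ and of $\mathsf B^+\times H$ in $g_2$. So it has no zero on $\Omega_1\times\Omega_2$. For $f_i\in C_c^\infty(\Omega_i)$ and $j\gg0$, the function $f_v=f_1*\delta_{\mu(\varpi^j)}*f_2$ thus has regular semisimple support.

The number $\J_v(f_v)$ is the matrix coefficient at $\mu(\varpi^j)$ of the smooth vectors $\pi_v(f_2)\check\lambda$ and $\lambda\circ\pi_v(f_1)$. For $j\gg0$ it is computed by Casselman's perfect pairing between the Jacquet modules $(\pi_v)_{R^+}$ and $(\check\pi_v)_{R^-}$ \cite[\S4.2]{Ca}. On these $\mu(\varpi)$ acts invertibly. It therefore suffices to show that vectors of this form span the two Jacquet modules.

The span in $(\pi_v)_{R^+}$ is stable under the torus. If it were proper, a nonzero $\mathsf B^+$-eigenfunctional on $\pi_v$ would kill it. That functional realizes $\check\pi_v$ as a unitary principal series, and $\check\lambda$ would vanish on the sections supported in the open $H$-orbit. By \cite[Theorem 1.6]{LLSS}, however, $\check\lambda$ is a nonzero multiple of the integral over this orbit. The argument for $R^-$ is the same.
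\end{proof}

\begin{lemma}\label{proj}
Let $\mathscr H$ be the spherical Hecke algebra of $G$ at the split places outside $S$. Some element of $\mathscr H$ acts on $L^2([G]/K)$ as the projection onto $\cA_\Pi^K$. The analogous statement holds for $\Pi$ in $L^2(Z(\A)\backslash[G'])$ at any fixed level.
\end{lemma}
\begin{proof}
The cusp forms of level $K$ form a finite-dimensional semisimple $\mathscr H$-module. Their orthogonal complement is the closed span of the pseudo-Eisenstein series attached to finitely many cuspidal data on proper Levi subgroups \cite[II.1]{MW}. For each datum, $\mathscr H$ acts through the ring of functions on a torus of unramified characters. That ring is finite over $\mathscr H$.

Suppose the kernel of the map to this ring were contained in the maximal ideal $\mathfrak m$ of $\Pi$. Then $\mathfrak m$ would be the system of eigenvalues of a representation induced from a cuspidal one. The split places have density one in $F'$. So the parametrization of \cite{VL} for the Levi subgroup would make $\sigma_n$ or $\sigma_{n+1}$ reducible, which is false.

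Hence the annihilator of the orthogonal complement of $\cA^K_\Pi$ contains an element congruent to $1$ modulo $\mathfrak m$. The proof for $G'$ is the same, using multiplicity one.
\end{proof}

\subsection{The formula with no legs}
\begin{proposition}\label{zero}
If $f$ and $f'$ match, then $\mathbb I_0(f)=\J_\Pi(f',0)$. In particular \eqref{goal} holds when $L(\Pi,\frac12)\neq0$.
\end{proposition}
\begin{proof}
At a split place $v\notin S$, insert the function $f_v$ of Lemma \ref{reg} and $f_v\otimes e_v$, where $e_v$ is the idempotent of a small compact open subgroup. This multiplies both sides by the same nonzero number. At the remaining split places, take an operator on $G'$ that projects onto $\Pi$ and whose image under $f_1\otimes f_2\mapsto f_1*f_2^\vee$ projects onto $\cA_\Pi$. It exists by Lemma \ref{proj}, since this map is a surjective ring homomorphism. Inserting it changes neither side.

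The two automorphic kernels are now finite sums of products of cusp forms, after integration over $[Z]$ in the case of $G'$. Their integrals over $[H]\times[H]$ and, against $\eta_2$, over $[H_1]\times[H_2]$ are $\mathbb I_0(f)$ and $\J_\Pi(f',0)$. By the support condition at $v$, the integrals converge absolutely and unfold to finite sums of regular semisimple orbital integrals. These agree term by term. The last claim follows from \eqref{upto} with $r=0$.
\end{proof}

\subsection{Test vectors for ramified twists}
Fix a nontrivial character $\psi$ of $\A_{F'}/(F'+\A)$, and enlarge $S$ so that $\psi$ is unramified outside $S$. Let $v\notin S$ be split. Let $\mathsf W^0$ be the spherical Whittaker function of $\pi_v$ with $\mathsf W^0(1)=1$. Write $N_i\subset\GL_i$ for the upper unipotent subgroup, and put
\[
\mathsf Z(\mathsf W,\chi,s)=\int_{N_n(F_v)\backslash\GL_n(F_v)}\mathsf W(h)\chi(\det h)|\det h|^sdh,\qquad\text{so that}\quad\mathsf Z(\mathsf W^0,1,s)=L_w(\Pi,s+\tfrac12).
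\]

\begin{lemma}\label{test}
There are $\xi_v\in\mathbb Z[1/p,\mu_p][G(F_v)]$ and an arbitrarily small open pro-$p$ subgroup $K^1_v\subset H(\cO_v)$ with the following properties. The group $K^1_v$ lies in $gK_vg^{-1}$ for every $g$ in the support of $\xi_v$, and $\mathsf Z(\xi_v\mathsf W^0,\chi,s)=\vol(K^1_v)$ for all $s$ and all tame $\chi$.
\end{lemma}
\begin{proof}
We modify the factor on $\GL_{n+1}$, by the usual argument for the Kirillov model. For $0\leq i\leq n$ we construct a combination $\mathsf W_i$ of translates of the spherical function and an open pro-$p$ group $K_i\subset\GL_i(\cO_v)$. We require that the restriction of $\mathsf W_i$ to $\GL_i$ is supported on $N_iK_i$ and equals $1$ on $K_i$. For $i=0$ take the spherical function.

Given $\mathsf W_{i-1}$, choose $j\geq1$ such that it is fixed by the congruence subgroup $K(j)$ of $\GL_i(\cO_v)$. Average its translates under the unipotent matrices with $(i+1)$-st column $x\in(\varpi^{-j}\cO_v)^i$, against $\psi(-x_i)$. On $\GL_i$ this cuts the support down to the matrices with last row congruent to $(0,\dots,0,1)$ modulo $\varpi^j$. So the result works, with $K_i=K_{i-1}K(j)$.

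For $i=n$ the zeta integral is $\vol(K_n)$ times a power of $p$. Take $K_v^1\subset K_n$ small enough, and rescale by a power of $p$.
\end{proof}

Let $\check\xi_v$ be the corresponding element for $\Pi_{\bar w}$, with the same $K^1_v$. Let $Q$ be a finite set of such places, and put
\[
\xi=\prod_{v\in Q}\vol(K^1_v)^{-1}\xi_v,\qquad\check\xi=\prod_{v\in Q}\vol(K_v^1)^{-1}\check\xi_v.
\]
Let $\chi$ be trivial at $S$, tame at $Q$ and unramified elsewhere. Replace the components of a matching pair $(f,f')$ at $Q$ by $\xi*1_{K_Q}*\check\xi^\vee$ and $(\xi*1_{K_Q})\otimes(\check\xi*1_{K_Q})$, and multiply both functions by $\chi^{-1}$. This gives a matching pair $(f_\chi,f'_\chi)$. The Flicker period is unchanged by $\chi$, and so are the zeta integrals at $S$. Hence Lemma \ref{test} gives
\begin{equation}\label{const}
\J^{S\cup Q}_{\Pi_\chi}(f'_\chi)=\J^S_\Pi(f').
\end{equation}
The uniqueness of invariant functionals gives, for $\phi$ and $\check\phi$ spherical at $Q$,
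\begin{equation}\label{euler}
z_{\xi\phi}=\prod_{v\in Q}L_w(\Pi,\tfrac12)^{-1}\,z_\phi,\qquad z'_{\check\xi\check\phi}=\prod_{v\in Q}L_{\bar w}(\Pi,\tfrac12)^{-1}\,z'_{\check\phi}.
\end{equation}

\section{Conclusions}

\subsection{Congruences with ramified twists}
Until the end of Section 6.3, $\ell$ is good and the root number is $+1$. Fix a matching pair $(f,f')$ and a tuple $a\in M_c^r$ with $\tau(a)\neq0$. Shrink $K$ at a place of $S$ other than $u$, so that automorphism groups of shtukas are $p$-groups. Let $\cO$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ that contains $\mu_p$ and over which all these data are defined. Choose dual lattices $\T\subset\V$ and $\check\T\subset\check\V$.

Let $\Gamma=\pi_1(U')$, and let $\gamma\in\Gamma$ be an element as in the definition of a good prime. Let $\Gamma_0$ be the kernel of the action of $\pi_1(\overline{U'})$ on $\V$. Fix an element $g$ of the commutator subgroup of $\Gamma_0$.

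For each $m\geq1$, use Chebotarev's theorem to choose a set $Q=Q_m$ of two split places outside $S$, with places $w_1,w_2$ above them. We require that the Frobenius elements at $w_1$ and $w_2$ tend to $\gamma$ and $\gamma g$ as $m\to\infty$. Every cocycle $\Gamma\to\mu_{\ell^m}$ vanishes at $g$. So we may also require that both Frobenius elements fix $\mu_{\ell^m}$ and that every such cocycle takes the same value on them.

By Poitou--Tate duality there is then a character
\[
\vartheta_m:\A_{F'}^\times/F'^\times\longrightarrow\mathbb Z/\ell^m
\]
that is trivial at $S$, is unramified away from $w_1$ and $w_2$, and has as residues at $w_1$ and $w_2$ two opposite generators of $\mathbb Z/\ell^m(-1)$. Put $\theta_m=\vartheta_m-\vartheta_m^c$ and
\[
A_m=\cO[\mathbb Z/\ell^m]=\cO[[t]]/\bigl((1+t)^{\ell^m}-1\bigr).
\]
The restriction of $(1+t)^{\vartheta_m}$ to $[\UU(1)]$ is a character with values in $A_m$. Its local system $\cL$ on $U'_Q=U'-\nu^{-1}Q$ is given by $(1+t)^{\theta_m}$, up to a sign convention that will not matter. Each character $\chi$ of $\mathbb Z/\ell^m$ thus gives a twist $\Pi_\chi$. Its root number is again $+1$. Indeed the local constants at $S$ are unchanged, and those at conjugate split places are inverse to each other.

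Below, ``bounded'' means bounded independently of $m$. The numbers
\[
E_m=\prod_{w\mid Q}\det(1-\Fr_w\mid\V)
\]
converge to a nonzero limit, by the choice of $\gamma$.

\begin{proposition}\label{cong}
There are an integer $C$ and elements $\mathbf D_m\in A_m$ such that:
\begin{enumerate}
\item the value of $\mathbf D_m$ at $t=0$ is $\ell^CE_m\,D_\Pi(f,f';a)$;
\item $\chi(\mathbf D_m)=0$ for every $\chi$ such that \eqref{goal} holds for $\Pi_\chi$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $H^1_c(\overline{U'_Q},\T)\to H^1_c(\overline{U'},\T)$ is onto. The obstruction to lifting further to $H^1_c(\overline{U'_Q},\T\otimes\cL)$ lies in $H^2_c(\overline{U'_Q},\T\otimes t\cL)$, which is a group of geometric coinvariants. Inertia at $w_1$ acts trivially on $\T$ and maps onto $\mathbb Z/\ell^m$. So this group is killed by the order of the finite group of geometric coinvariants of $\T$. After scaling $a$ once and for all, we may therefore lift it to a tuple $\mathbf a$ in $H^1_c(\overline{U'_Q},\T\otimes\cL)$ for every $m$.

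By \eqref{const}, the number $D_{\Pi_\chi}(f_\chi,f'_\chi;\chi(\mathbf a))$, formed with the set $S\cup Q$, equals
\begin{equation}\label{family}
\sum_\phi z_{\chi\cdot\xi f\phi}(\chi(\mathbf a))\,z'_{\chi^{-1}\cdot\check\xi\check\phi}(\chi(\mathbf a))-\J^S_\Pi(f')\,\mathsf p(\chi(\mathbf a)).
\end{equation}
Here $\phi$ runs over a fixed basis of $\cA^K_\Pi$. We claim that, as a function of $\chi$, each factor is an element of $A_m[1/\ell]$ with bounded denominator.

The morphism $\tilde\iota_r(\phi)$ does not depend on $m$. A fixed multiple of it is a morphism from $\T^{\boxtimes r}$ to the cohomology with $\cO$-coefficients of an open substack of $\Sht^r_G$ of finite type. Tensor it with $\cL^{\boxtimes r}$ and apply it to $\mathbf a$. This gives a compactly supported class on $\Sht^r_G$ with coefficients in $\cL^{\boxtimes r}$.

Each element in the support of $\xi$ defines a finite map to $\Sht^r_G$ from the stack of $H$-shtukas with level $\prod_vK^1_v$ at $Q$. On that stack $\cL^{\boxtimes r}$ is trivialized, so the pullback of our class has an integral in $A_m$. By Section \ref{twist}, the first factor in \eqref{family} is a combination of these integrals. The volume of $\prod_vK^1_v$ in the definition of $z$ cancels the one in the definition of $\xi$. So the coefficients lie in $\cO$, up to a fixed constant. The same argument applies to $z'$.

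For $\mathsf p$, look at \eqref{pdef}. The first determinant is an Euler product with coefficients in $A_m$. The second is a power series with coefficients in $A_m[1/\ell]$ of bounded denominator. Their product is a polynomial, so its value at $T=1$ has bounded denominator. This proves the claim.

Let $\mathbf D_m$ be $\ell^C$ times \eqref{family}, for $C$ large. Then (2) follows from \eqref{Dval}. For trivial $\chi$, the first term of \eqref{family} is $E_m$ times that of \eqref{Ddef}, by \eqref{euler}. The same holds for the second, since removing $Q$ multiplies $\mathsf p$ by $E_m$. This gives (1).
\end{proof}

\subsection{Nonvanishing in the limit}
We say that elements of the rings $A_m$ converge if their lifts converge in the $(\ell,t)$-adic topology of $\cO[[t]]$. Every sequence has a convergent subsequence.

\begin{proposition}\label{nonvan}
Suppose that $\V\not\simeq\check\V$. For a suitable $g$, and after passing to a subsequence, there are $\mathbf L_m\in A_m$ converging to a nonzero element of $\cO[[t]]$ such that $\chi(\mathbf L_m)\neq0$ implies $L(\Pi_\chi,\frac12)\neq0$.
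\end{proposition}
\begin{proof}
\emph{Step 1: the choice of $g$.} Let $x$ and $y$ be cocycles of $\Gamma$ with values in $\V$ and $\check\V$. By weights they are locally trivial at $S$. So their cup product is zero in $H^2(U',\Ql(1))$, and $y\cup x=d\kappa$ for a continuous cochain $\kappa$. On the commutator subgroup of $\Gamma_0$ the map $\kappa$ is additive, and
\begin{equation}\label{comm}
\kappa([g_1,g_2])=\langle y(g_2),x(g_1)\rangle-\langle y(g_1),x(g_2)\rangle .
\end{equation}
Thus $\kappa(g)$ is a bilinear form on $H^1(\Gamma,\check\V)\times H^1(\Gamma,\V)$. Lift $c$ to the geometric Galois group of $F$, and put $\beta_g=\kappa(g)-\kappa(g^c)$. We claim that $\beta_g$ is nondegenerate for some $g$.

The image of $\pi_1(\overline{U'})$ on $\V$ is a compact $\ell$-adic Lie group with semisimple Lie algebra \cite[\S1.3]{De}. By the theorems of Lazard and Whitehead, its $H^1$ with values in $\V$ or $\check\V$ vanishes. So restriction to $\Gamma_0$ is injective on both Selmer groups. Choose bases of them. Evaluation gives a $\Gamma$-equivariant map $\Gamma_0\to\V^\rho\oplus\check\V^\rho$. As $\V$ and $\check\V$ are irreducible and not isomorphic, its image spans the target. By \eqref{comm}, the forms $\kappa(g)$ span all bilinear forms.

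Identify the two Selmer groups by $J$. Then $\kappa(g^c)$ is the transpose of $\kappa(g)$, up to a fixed sign. So the $\beta_g$ form an additive group spanning either all alternating forms or all symmetric forms. Such a group is Zariski dense in its span. Since $\rho$ is even by Proposition \ref{spin}(3), it contains a nondegenerate form. We fix such a $g$.

\emph{Step 2: a reciprocity law.} Choose $\cO$-lattices of cocycles $x$ and $y$ spanning the two Selmer groups, and choose $\kappa$ bilinearly. After shrinking the lattices, all three cochains are integral, each $y$ is a coboundary at $S$, and $y(\gamma)\in(\gamma-1)\check\T$, and likewise for $\gamma^c$. Fix $i$ and let $m$ be large in terms of $i$. We claim that
\begin{equation}\label{recip}
x\cup\theta_m=0\text{ in }H^2(U'_Q,\T/\ell^i)\quad\Longrightarrow\quad\beta_g(y,x)\equiv0\bmod\ell^i\text{ for all }y.
\end{equation}

Work modulo $\ell^i$ and write $x\cup\theta_m=dx'$. Then $\kappa\cup\theta_m+y\cup x'$ is a $2$-cocycle with values in $\cO/\ell^i(1)$, so its local invariants add up to zero. At $S$ they vanish, since $\theta_m$ is trivial and $y$ is a coboundary there. At $w\mid Q$ write $y=dy_w$. The cocycle is then cohomologous to $(\kappa-y_w\cup x)\cup\theta_m$, in which the first factor is an unramified cocycle. Up to a universal sign, the invariant is the residue of $\theta_m$ at $w$ times
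\[
h(\Fr_w)=\kappa(\Fr_w)-\langle y_w,x(\Fr_w)\rangle .
\]
The four Frobenius elements may be replaced by $\gamma,\gamma g,\gamma^c,\gamma^cg^c$. The corresponding residues are a generator times $1,-1,-1,1$. Since $x(g)=y(g)=0$, we have $h(\gamma g)-h(\gamma)=\kappa(g)$, and similarly for $g^c$. This proves \eqref{recip}.

\emph{Step 3: the elements $\mathbf L_m$.} Let $\mathbf M_m$ be $H^1$ of $\overline{U'_Q}$ with coefficients in $\T\otimes\cL$, with compact supports towards $S$ and no support condition towards $Q$. With these supports $H^0$ and $H^2$ vanish for every local system. So $\mathbf M_m$ is finite free over $A_m$, and its formation commutes with change of coefficients.

There is an exact sequence
\[
0\to H^1_c(\overline{U'},\T)\to\mathbf M_m/t\to\T_Q\to0,
\]
where $\T_Q$ is a lattice in the sum of the stalks of $\V(-1)$ at the geometric points above $Q$. The determinant of $1-\Fr$ on $\T_Q$ converges to a nonzero limit. So for large $m$, the kernel of $1-\Fr$ on $\mathbf M_m/t$ is a fixed lattice in $\Sel$. Its cokernel has bounded rank and bounded torsion.

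Over the local ring $A_m$, we can therefore choose bases of source and target in which $1-\Fr$ is the direct sum of an identity matrix and a square matrix $\Psi_m$ of bounded size. Put $\mathbf L_m=\det\Psi_m$. If $\chi(\mathbf L_m)\neq0$, then $1-\Fr$ is invertible on the specialization of $\mathbf M_m$ at $\chi$. The space $M$ for $\Pi_\chi$ is a subquotient of it, so $L(\Pi_\chi,\frac12)\neq0$.

Pass to a subsequence along which $\Psi_m$ converges to a matrix $\Psi$ over $\cO[[t]]$. Suppose that $\det\Psi=0$. Then $\Psi$ kills a vector with nonzero constant term. For each $i$ and large $m$, this vector gives a Frobenius invariant of $\mathbf M_m/(\ell^i,t^2)$, and hence a class in $H^1(U'_Q,\T\otimes\cL/(\ell^i,t^2))$.

Its reduction modulo $t$ is divisible only by a bounded power of $\ell$. By the bound on torsion, a fixed multiple of that reduction comes from a class $x_i$ in the lattice of Step 2. Thus the $x_i$ stay away from $0$ as $i\to\infty$. Since $x_i$ deforms modulo $(\ell^i,t^2)$, we have $x_i\cup\theta_m=0$ modulo $\ell^i$. By \eqref{recip}, $\beta_g(y,x_i)\to0$ for all $y$. This contradicts Step 1, so $\det\Psi\neq0$.
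\end{proof}

When $\V\simeq\check\V$ the forms $\beta_g$ can all be degenerate, as for the anticyclotomic heights of Bertolini--Darmon \cite{BD}. This is why the proof below uses the congruence twice.

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
By Section 4.2 and Proposition \ref{zero}, we must prove \eqref{goal} when $\ell$ is good and the root number is $+1$. By \eqref{Dval} it suffices to show that $D_\Pi(f,f';a)=0$.

Suppose first that $\V\not\simeq\check\V$, and take $g$ as in Proposition \ref{nonvan}. If $\chi(\mathbf L_m)\neq0$, then \eqref{goal} holds for $\Pi_\chi$ by Proposition \ref{zero}, so $\chi(\mathbf D_m)=0$. Hence $\mathbf D_m\mathbf L_m=0$ in $A_m$. Pass to a subsequence along which both factors converge. Since $\cO[[t]]$ is a domain, $\mathbf D_m\to0$. Setting $t=0$ and using $\lim E_m\neq0$, we get $D_\Pi(f,f';a)=0$.

In general, take $g=1$, and let $\chi$ be a nontrivial character of $\mathbb Z/\ell^m$. Inertia at $w_1$ acts on $\V\otimes\cL_\chi$ by a nontrivial scalar character of odd order. So this irreducible local system is not isomorphic to its Tate dual. The prime $\ell$ is good for it, since we can multiply a lift of $\gamma$ by an element of inertia at $w_1$ to make it act trivially on $\cL_\chi$. By the first case, \eqref{goal} holds for $\Pi_\chi$.

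Thus every nontrivial character kills $\mathbf D_m$. So $\mathbf D_m$ is an $\cO$-multiple of the sum of the group elements, and its value at $t=0$ is divisible by $\ell^m$. Letting $m\to\infty$ gives $D_\Pi(f,f';a)=0$.
\end{proof}

\subsection{Further consequences}
\begin{proof}[Proof of Theorem \ref{unram}]
Give all maximal compact subgroups volume $1$, and put $\mathsf q=q^{g_X-1}$. Take $\epsilon\in F'^\times$ with $\bar\epsilon=-\epsilon$, and put $\varsigma=\prod_{v\text{ inert}}(-1)^{v(\epsilon)}$. From $\bar{\mathsf s}=\mathsf s^{-1}$ one finds $x(\gamma)\in\epsilon^{N/2}F^\times$. So $1_K$ matches $\varsigma^{N/2}1_{K'}$, and we have to compute $\J^\natural_\Pi(1_{K'})$.

The conductor of $\psi$ is given by an idele $\mathfrak d\in\A^\times$ whose divisor is a canonical divisor of $X$ plus the divisor of $\epsilon$. Thus $|\mathfrak d|=\mathsf q^{-2}$. As $\eta$ has root number $1$, it is trivial on the canonical class, so $\eta(\mathfrak d)=\varsigma$. Let $\Phi_m\in\Pi_m$ be the spherical vector whose Whittaker function is the left translate of the normalized unramified one by $\mathrm{diag}(\mathfrak d^{m-1},\dots,\mathfrak d,1)$. The Rankin--Selberg unfolding gives
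\[
\frac{\mathscr P_1(\Phi_n\otimes\Phi_{n+1},s)}{L(\Pi,s+\frac12)}\bigg|_{s=0}=\mathsf q^{2\binom n2-4\binom{n+1}3}.
\]

By \cite[\S12]{VL}, $\sigma_m$ extends to a parameter of $\UU(W_m)$. So $L(\Pi_m,\mathrm{As}^{(-1)^{m-1}},s)$ has a pole at $s=1$ \cite[\S8]{GGP}. Write $L^*$ for the value of $(1-q^{1-s})L$ at $s=1$. Put $e_m=m+3\binom m2-2\binom{m+1}3$, and let $h_X$ be the volume of the degree zero idele classes of $F$. Unfolding against the mirabolic Eisenstein series and taking residues \cite{JS,Fl} gives
\begin{align*}
\mathscr P_2(\Phi_m)&=\frac m{h_X}\,\varsigma^{(m-1)\binom m2}\,\mathsf q^{e_m}L^*(\Pi_m,\mathrm{As}^{(-1)^{m-1}}),\\
\langle\Phi_m,\Phi_m\rangle&=\frac{2m}{h_X}\,\mathsf q^{2e_m}L^*(\Pi_m\times\check\Pi_m).
\end{align*}
In the first formula, the factor $m$ counts the degrees modulo the center. The exponent $e_m$ is the sum of $m$ from Riemann--Roch, $\binom m2$ from the measure on $N_m$, and $2\binom m2-2\binom{m+1}3$ from the translation. The second formula is the same computation over $X'$.

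Now $(n-1)\binom n2+n\binom{n+1}2\equiv N/2\bmod2$, and
\[
2\tbinom n2-4\tbinom{n+1}3-e_n-e_{n+1}=-(n+1)^2 .
\]
Hence $\J^\natural_\Pi(\varsigma^{N/2}1_{K'})=\frac14\mathsf q^{-(n+1)^2}L(\Pi,\mathrm{Ad},1)^{-1}$, and Theorem \ref{main} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
Apply Propositions \ref{cliff} and \ref{spin} to $\check\Pi$. If the root number is $-1$, then $\check z=0$. Otherwise $\check z_{\check\phi}$ is a linear form in $\check\phi$ times a fixed twisted trace $\check\tau$ on $\check M$. Let $\varphi\in\cA_\Pi^K$ represent this linear form, divided by $\vol(K_H)$, under $\langle\ ,\ \rangle_K$. Let $\tau_r\in M^{\otimes r}$ represent $(-1)^{r/2}\check\tau|_{\check M^{\otimes r}}$. By \eqref{cup}, $Z^r_\Pi=\varphi\otimes\tau_r$.

The dual of $\check M/(1-\Fr)\check M$ is $\Sel$, so the claims about $\tau_r$ are Proposition \ref{spin}(3). Since $\mathscr L(\Pi,s+\frac12)$ is even and nonzero, some even derivative is nonzero at $s=0$. If $\J^\natural_\Pi(f')\neq0$, Theorem \ref{main} then shows that $\varphi\neq0$.

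In the situation of Theorem \ref{unram}, the root number is the value of $\det(\sigma_n\otimes\sigma_{n+1})$ on the canonical class of $X'$. That class comes from $X$, so the value is $1$. The previous proof shows that $\J^\natural_\Pi(1_{K'})\neq0$.
\end{proof}

\begin{thebibliography}{BZSV}
\bibitem[AAG]{AAG} A. Aizenbud, N. Avni, D. Gourevitch, \emph{Spherical pairs over close local fields}, Comment. Math. Helv. 87 (2012).
\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[BD]{BD} M. Bertolini, H. Darmon, \emph{Derived $p$-adic heights}, Amer. J. Math. 117 (1995).
\bibitem[Bi]{Bi} P. Bieker, \emph{A higher Gross--Zagier type formula for moduli of shtukas at deeper level}, arXiv:2607.07531.
\bibitem[Ca]{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.
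\bibitem[Ch]{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, vol. 1, Cambridge, 2014.
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[DZ]{DZ} D. Disegni, W. Zhang, \emph{Gan--Gross--Prasad cycles and derivatives of $p$-adic $L$-functions}, arXiv:2410.08401.
\bibitem[Fl]{Fl} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).
\bibitem[GGP]{GGP} W. T. Gan, B. Gross, D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
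\bibitem[GKZ]{GKZ} B. Gross, W. Kohnen, D. Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).
\bibitem[HS]{HS} B. Howard, A. Shnidman, \emph{A Gross--Kohnen--Zagier formula for Heegner--Drinfeld cycles}, Adv. Math. 351 (2019).
\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem[JR]{JR} H. Jacquet, S. Rallis, \emph{On the Gross--Prasad conjecture for unitary groups}, in On certain $L$-functions, Clay Math. Proc. 13, 2011.
\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[LL]{LL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[VL]{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
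\bibitem[LZ]{LZ} V. Lafforgue, X. Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.
\bibitem[LP]{LP} M. Larsen, R. Pink, \emph{On $\ell$-independence of algebraic monodromy groups in compatible systems of representations}, Invent. Math. 107 (1992).
\bibitem[Li]{Li} H. Li, \emph{A Gross--Kohnen--Zagier type formula for moduli of shtukas with Iwahori level structures}, arXiv preprint, 2019.
\bibitem[LLSS]{LLSS} J.-S. Li, D. Liu, F. Su, B. Sun, \emph{Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, arXiv:2109.05272.
\bibitem[LW]{LW} S. Liu, Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.
\bibitem[MT]{MT} B. Mazur, J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
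\bibitem[TW]{TW} R. Taylor, A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).
\bibitem[Wa]{Wa} Z. Wang, \emph{Special cycle on shtukas and categorical trace}, arXiv:2509.05526.
\bibitem[X]{X} C. Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.
\bibitem[Y]{Y} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, Duke Math. J. 156 (2011).
\bibitem[YZ1]{YZ1} Z. Yun, W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. 186 (2017).
\bibitem[YZ2]{YZ2} Z. Yun, W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions (II)}, Ann. of Math. 189 (2019).
\bibitem[Z1]{Z1} W. Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. 188 (2012).
\bibitem[Z2]{Z2} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).
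\end{thebibliography}
\end{document}
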